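\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{defn}[equation]{Definition}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\RP{\mathbb{RP}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Wh}{\mathrm{Wh}}

\title{The range of existence of normal microbundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A locally flat $n$--dimensional submanifold of a topological manifold need not have a normal microbundle. It has one if its codimension $q$ is at most two and, by a theorem of Stern from 1975, if $q\geq \max\{n-3,7\}$. We prove that for $n\geq 16$ these results cannot be improved: in every codimension $3\leq q\leq n-4$ there is a piecewise linear submanifold with no topological normal microbundle. This completes the answer to Milnor's existence problem in these dimensions. The examples are built from the $E_8$ hypersurface singularity. We also show that a closed almost parallelizable manifold of dimension $n=4k\geq 16$ immerses in $\R^{2n-4}$ with a normal microbundle exactly when its signature is divisible by $16$. In particular, Cohen's immersion theorem fails for piecewise linear manifolds if the immersions are required to have normal microbundles.
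\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $M^n\subset N^{n+q}$ be a locally flat submanifold of a topological manifold. We assume that $M$ is closed and that $N$ has no boundary. A \emph{normal microbundle} of $M$ is a retraction of a neighbourhood onto $M$ which, near each point of $M$, looks like the projection $\R^n\times\R^q\to\R^n$. By Kister's theorem \cite{Kister}, one exists exactly when $M$ has a tubular neighbourhood, that is, a neighbourhood which is an $\R^q$--bundle with zero section $M$.

Milnor introduced the notion and raised the problem of existence in \cite{MilnorMicro}. He proved that a normal microbundle exists after $N$ is multiplied by a Euclidean space of large dimension. Rourke and Sanderson showed that some stabilization is necessary: they found a $19$--sphere in a $29$--manifold with no normal microbundle \cite{RSexample}. What remains is to find the range of dimensions.

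\begin{question}\label{q:main}\

(a) For which pairs $(n,q)$ does every locally flat $M^n\subset N^{n+q}$ have a normal microbundle?

(b) How large must $q$ be for a given $M^n$ to embed, or at least immerse, in $\R^{n+q}$ with a normal microbundle?
\end{question}

\subsection{Arbitrary ambient manifolds}
Normal microbundles always exist for $q\leq 2$ \cite{Brown,KS2}. For large codimension, after work of Hirsch \cite{HirschNormal} and, in the piecewise linear (PL) category, of Haefliger and Wall \cite{HW}, Stern proved existence for $q\geq n-3$ and $q\geq 7$ \cite{Stern}. Our main result says that existence fails in all the codimensions in between.

\begin{theorem}\label{th:main}
Let $n\geq 16$.

(a) For every $q$ with $3\leq q\leq n-4$ there are closed PL manifolds $M^n\subset N^{n+q}$ such that $M$ is a locally flat PL submanifold with no topological normal microbundle.

(b) Consequently, every locally flat $n$--dimensional submanifold of codimension $q$ has a normal microbundle if and only if $q\leq 2$ or $q\geq n-3$.
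\end{theorem}

The examples are explicit. Let $P^{4k}$ be Milnor's manifold, the union of the Milnor fibre of the germ $z_0^5+z_1^3+z_2^2+\dots+z_{2k}^2$ and the cone over its link. For $n=4k+r$ with $k\geq 4$, an example of codimension $n-4$ is
\begin{equation}\label{eq:example}
P^{4k}\times(\RP^1)^r\ \subset\ S^{8k-4}\times(\RP^2)^r .
\end{equation}

The proof studies an invariant $\omega\in\Z/2$ of stable Euclidean bundles over $S^{4k}$, defined in section~\ref{s:omega} through concordance theory. We show that for fibre homotopically trivial bundles it equals one eighth of a signature, modulo two. Then we prove a product formula: adding a vector bundle multiplies the obstruction by the top Stiefel--Whitney class. This carries the obstruction to the dimensions where there is no signature.

\subsection{Euclidean space}
We say that $M^n$ \emph{immerses in $\R^{n+q}$ with a normal microbundle} if the total space of some $\R^q$--bundle over $M$ admits a local homeomorphism to $\R^{n+q}$. An embedding with a normal microbundle is a special case. A closed connected topological manifold is \emph{almost parallelizable} if its tangent microbundle is stably trivial off a point.

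\begin{theorem}\label{th:eucl}\

(a) Let $M$ be an almost parallelizable topological manifold of dimension $n=4k\geq 16$. Then $M$ immerses in $\R^{2n-3}$ with a normal microbundle, and the following are equivalent:
\begin{enumerate}
\item $M$ immerses in $\R^{2n-4}$ with a normal microbundle,
\item the signature $\sigma(M)$ is divisible by $16$.
\end{enumerate}

(b) For every $n\geq 16$ there is a closed PL $n$--manifold which has a locally flat embedding in $\R^{n+5}$, but does not immerse in $\R^{2n-6}$ with a normal microbundle.
\end{theorem}

By Cohen's theorem \cite{Cohen}, a closed smooth $n$--manifold immerses in $\R^{2n-\alpha(n)}$, where $\alpha(n)$ is the number of ones in the binary expansion of $n$. Theorem~\ref{th:eucl} shows that the corresponding statement about normal microbundles of PL manifolds is false, see Example~\ref{ex:cohen}.

For submanifolds of Euclidean space, Stern's bound is therefore sharp when $4$ divides $n$, and it can be lowered by at most two for the other $n\geq16$. We do not close this last gap, and we do not settle Question~\ref{q:main}(a) for $n<16$.

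\subsection{}
The link between the signature and the destabilization of Euclidean bundles is due to Weiss \cite{WeissGromoll}, who used it to bound the position of the Milnor sphere in the Gromoll filtration; see also the appendix of \cite{CS}. Through smoothing theory, Proposition~\ref{pr:sixteen} is essentially the sharp form of that bound, and we do not claim it as new. We prove it in full because our application depends on the exact dimension. The proof inserts a disc bundle into a manifold of large genus, a method used by Galatius and Randal-Williams \cite{GRWPont} and by Krannich and Kupers \cite{KK}.

The description of $\Top/\Top(q)$ by the Whitehead spectrum, recalled in \ref{ss:calculus}, is due to Waldhausen and to Weiss and Williams \cite{Wald,WW1}. Our contribution is the product formula, Theorem~\ref{th:product}, and the resulting answer to Question~\ref{q:main}.

\section{Definitions and preliminary facts}\label{s:prelim}

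\subsection{The stable normal class}
Let $\Top(q)$ be the group of homeomorphisms of $\R^q$ fixing the origin, and $G(q)$ the monoid of homotopy equivalences of $S^{q-1}$. Their stabilizations are $\Top$ and $G$. Quotients such as $\Top/\Top(q)$ are homotopy quotients. A \emph{stable bundle} over a space $X$ is a map $X\to B\Top$. It \emph{reduces to rank $q$} if it lifts, up to homotopy, to $B\Top(q)$. This property is preserved by pulling back and by increasing $q$.

The \emph{stable normal class} of $M\subset N$ is $\tau_N|_M-\tau_M$, where $\tau$ denotes the tangent microbundle. We write $\nu_M=-\tau_M$.

\begin{lemma}\label{le:normal}
(a) If $M^n\subset N^{n+q}$ has a normal microbundle, then its stable normal class reduces to rank $q$.

(b) Let $n\geq5$ and $q\geq 1$. Then $M^n$ immerses in $\R^{n+q}$ with a normal microbundle if and only if $\nu_M$ reduces to rank $q$.
\end{lemma}

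\begin{proof}
If $U$ is the total space of an $\R^q$--bundle $\nu$ over $M$, then $\tau_U|_M\cong\tau_M\oplus\nu$ \cite{MilnorMicro}. This gives (a) and the necessity in (b). If $\nu$ represents $\nu_M$, then $\tau_U$ is stably trivial. By smoothing theory \cite[Essay IV]{KS}, $U$ has a stably parallelizable smooth structure. Since $U$ is open, it is parallelizable, and it immerses in $\R^{n+q}$ by \cite{HirschOpen}.
\end{proof}

\subsection{Fibre homotopically trivial bundles over spheres}\label{ss:Lambda}
Let $n=4k\geq 8$. Set
\[
\Lambda_n=\ker\big(J:\pi_n(B\Top)\to\pi_n(BG)=\pi^s_{n-1}\big),\qquad
\lambda(\xi)=\langle L_k(\xi),[S^n]\rangle ,
\]
where $L_k$ is the rational Hirzebruch class. The group $\Lambda_n$ is the image of $\pi_n(G/\Top)$, and the surgery obstruction $\pm\lambda/8$ identifies $\pi_n(G/\Top)$ with $\Z$ \cite[Essay V]{KS}. Hence
\begin{equation}\label{eq:lambda}
\lambda:\Lambda_n\to 8\Z\quad\text{is an isomorphism.}
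\end{equation}

For a closed connected $n$--manifold $M$ let $c:M\to S^n$ be the map collapsing the complement of a coordinate ball. If $M$ is almost parallelizable, then it is orientable and $\nu_M=c^*\xi_M$ for some $\xi_M\in\pi_n(B\Top)$. The top homology class of the Thom spectrum of $\nu_M$ is spherical. Since $c$ has degree one, the same holds for the Thom spectrum $S^0\cup_{J\xi_M}e^n$ of $\xi_M$, so $J\xi_M=0$. Together with the signature theorem this gives
\begin{equation}\label{eq:xiM}
\nu_M=c^*\xi_M,\qquad \xi_M\in\Lambda_n,\qquad \lambda(\xi_M)=-\sigma(M).
\end{equation}

\subsection{The manifold associated with the $E_8$ singularity}\label{ss:P}
Let $k\geq2$ and consider $z_0^5+z_1^3+z_2^2+\dots+z_{2k}^2$ on $(\C^{2k+1},0)$. Its link $K\subset S^{4k+1}$ is a homotopy sphere. It bounds the Milnor fibre $F\subset S^{4k+1}$, which is parallelizable and has signature $\pm8$ \cite{Brieskorn,MilnorSing}.

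Choose a smooth triangulation of $(S^{4k+1},F)$. By the generalized Poincar\'e theorem $K$ is a PL sphere. Therefore
\[
P^{4k}=F\cup \mathrm{cone}(K)\subset \mathrm{cone}(S^{4k+1})=D^{4k+2}
\]
is a closed, almost parallelizable PL manifold of signature $\pm 8$. PL embeddings of codimension at least three are locally flat \cite{Zeeman}. So $P^{4k}$ is a locally flat submanifold of $\R^{4k+q}\subset S^{4k+q}$ for every $q\geq3$.

\subsection{The Whitehead spectrum}\label{ss:calculus}
For a finite dimensional inner product space $V$ put
\[
E(V)=\Top(V\oplus\R^\infty)/\Top(V),\qquad E_O(V)=O(V\oplus\R^\infty)/O(V).
\]
These are continuous functors of $V$ with respect to isometric embeddings. The homotopy fibres of $E(\R^j)\to E(\R^{j+1})$ and $E_O(\R^j)\to E_O(\R^{j+1})$ are
\[
A_j=\Top(j+1)/\Top(j)\qquad\text{and}\qquad S^j=O(j+1)/O(j).
\]
We use the following known results.

\smallskip
\noindent{\bf (F1)} For $j\geq5$ the pair $(A_j,S^j)$ is $(j+2)$--connected, and $\pi_{j+3}(A_j,S^j)$ is the fundamental group of the space of smooth concordances of $D^j$. See \cite[Essay V]{KS}, \cite{BL} and \cite{Cerf}.

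\smallskip
\noindent{\bf (F2)} The spaces $A_j$ form a spectrum $\mathbf A$, which receives a map from the sphere spectrum $\{S^j\}$. The cofibre $\Wh$ is the smooth Whitehead spectrum of a point \cite{Wald}. It is $2$--connected and $\pi_3(\Wh)=\Z/2$ \cite{BW,Rognes}. By Igusa's stability theorem \cite{Igusa}, the stabilization map $\pi_{j+3}(A_j,S^j)\to\pi_3(\Wh)$ is bijective for $j\geq 11$.

\smallskip
\noindent{\bf (F3)} The sphere spectrum and $\mathbf A$ are the first derivatives of $E_O$ and $E$ in orthogonal calculus. In particular $O(1)$ acts on them and on $\Wh$. Let $O(1)$ act on the one--point compactification $S^V$ by $-1$, and put
\[
\Psi(V)=(S^V\wedge \Wh)_{hO(1)}.
\]
The first Taylor approximation of $E$, followed by $\mathbf A\to\Wh$, is a natural map
\[
t:E(V)\to\Omega^\infty\Psi(V)
\]
with a null--homotopy on $E_O(V)$. For $V=\R^j$, its restriction to the pair $(A_j,S^j)$ is the stabilization map followed by the projection $S^V\wedge\Wh\to\Psi(V)$. See \cite{WeissOC}, \cite{WW1} and \cite[\S1]{WWsurvey}. As usual, functors are replaced by naturally equivalent ones where necessary.

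\smallskip
\noindent{\bf (F4)} The map $O/O(j)\to G/G(j)$ is $(2j-3)$--connected \cite{Haefliger}.

\smallskip
By (F1) and induction over the fibrations above, the pair $(E(\R^j),E_O(\R^j))$ is $(j+2)$--connected for $j\geq5$. In particular $E(\R^j)$ is $(j-1)$--connected.

\section{The signature and reductions to rank $n-4$}\label{s:sign}

\subsection{}
We start with a consequence of the signature formula for fibre bundles.

\begin{lemma}\label{le:bundle}
Let $Z\to B$ be an oriented topological fibre bundle whose fibre is a closed manifold of dimension $2m$, with $m$ even. If $B$ is a closed, connected, stably parallelizable smooth $4$--manifold, then $16$ divides $\sigma(Z)$.
\end{lemma}

\begin{proof}
The $m$-th real cohomology groups of the fibres form a flat vector bundle $H$ over $B$, with a nondegenerate symmetric form. Split it as $H^+\oplus H^-$, with the form positive on $H^+$ and negative on $H^-$. The formula of Atiyah and Meyer \cite{Atiyah,Meyer} reads
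\[
\pm\sigma(Z)=\Big\langle \sum_i 2^i\,\mathrm{ch}_i(H^+_\C-H^-_\C)\cdot L(B),[B]\Big\rangle .
\]
It holds for topological bundles over a smooth base: the Leray--Serre spectral sequence identifies $\pm\sigma(Z)$ with the signature of $B$ with coefficients in $H$ \cite{Meyer}.

Here $L(B)=1$ and $\mathrm{ch}_2(H^\pm_\C)=p_1(H^\pm)$. Since $H$ is flat, $p_1(H^+)+p_1(H^-)$ vanishes rationally. Thus
\[
\pm\sigma(Z)=8\,\langle p_1(H^+),[B]\rangle .
\]
Modulo two, $p_1(H^+)=w_2(H^+)^2$. This square is zero because the second Wu class of $B$ vanishes.
\end{proof}

\subsection{}
In this subsection a \emph{framed bundle} is a smooth bundle of compact manifolds with a trivialization of the vertical tangent bundle. Near the boundary of the fibres, both the bundle and the framing are required to be constant. We need two theorems about such bundles, with fibres of dimension $d=2m\geq 6$.

\smallskip
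\noindent{\bf (M)} A framed $D^d$--bundle over $S^3$, standard over the base point, has a topological trivialization relative to the boundary, by the Alexander trick. Comparing the framing with this trivialization gives a map
\[
S^{d+3}=(S^3\times D^d)/(S^3\times\partial D^d\cup *\times D^d)\to\Top(d).
\]
Every element of $\pi_{d+3}(\Top(d))$ arises in this way. This is the framed form of Morlet's theorem, which identifies the classifying space of framed disc bundles with a union of components of $\Omega^d\Top(d)$. See \cite{BL} and \cite[Essay V]{KS}.

\smallskip
\noindent{\bf (GR)} Let $\widehat W$ be the connected sum of $g$ copies of $S^m\times S^m$, and let $W$ be the complement of an open disc in it. Frame $W$ as the boundary connected sum of $g$ standard framed pieces. Let $\mathcal M$ be the corresponding component of the classifying space of framed $W$--bundles. For large $g$, the Pontryagin--Thom map from $\mathcal M$ to the component of $\Omega^{\infty+d}S^\infty$ containing its image is an isomorphism on integral homology in degrees at most $4$. This is a case of the theorems of Galatius and Randal-Williams \cite{GRW}.

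\begin{prop}\label{pr:sixteen}
Let $n=4k\geq12$. If $\xi\in\Lambda_n$ reduces to rank $n-4$, then $16$ divides $\lambda(\xi)$.
\end{prop}

\begin{proof}
Put $d=n-4=2m$, so that $m$ is even and $d\geq 8$. Let $\gamma\in\pi_{d+3}(\Top(d))$ be the clutching class of a reduction of $\xi$. We construct a bundle as in Lemma~\ref{le:bundle} with signature $\pm\lambda(\xi)$.

Take $W$ as in (GR). Its framing extends stably over $\widehat W$. Indeed, the obstruction lies in $\pi_{d-1}(SO)=\Z$ and is detected by the signature of $\widehat W$, which is zero \cite[\S3]{KM}. Fix such an extension. Then capping off the fibres turns any framed $W$--bundle into a $\widehat W$--bundle with a stable vertical framing.

By (M), $\gamma$ comes from a framed disc bundle over $S^3$. Substitute it for $S^3\times D^d$ in $S^3\times W$, where $D^d$ is a standard framed disc in the interior of $W$. The result is classified by a map $\varphi:S^3\to\mathcal M$. Let $Q\to S^3$ be the capped bundle. It has a topological trivialization $Q\cong S^3\times\widehat W$. Under it, the stable vertical framing differs from the product framing by
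\begin{equation}\label{eq:diff}
S^3\times\widehat W\longrightarrow S^{d+3}\stackrel{\gamma}{\longrightarrow}\Top(d)\longrightarrow\Top ,
\end{equation}
where the first map is a collapse of degree one.

Give $S^3$ the stable framing which extends over $D^4$. The image of $\varphi$ in $\pi_3(\Omega^{\infty+d}S^\infty)=\pi^s_{d+3}$ is the Pontryagin--Thom class of the stably framed manifold $Q$. This class depends only on the underlying topological framing. The product framing of $S^3\times\widehat W$ bounds, and changing it by \eqref{eq:diff} adds $\pm J\xi=0$. So $\varphi$ becomes null--homotopic in $\Omega^{\infty+d}S^\infty$.

By (GR) and the Atiyah--Hirzebruch spectral sequence, the Pontryagin--Thom map is injective on three--dimensional framed bordism. Hence $\varphi$ extends over a compact stably framed $4$--manifold $B_0$ with framed boundary $S^3$. We may take $B_0$ connected. Let $Z_0\to B_0$ be the corresponding capped bundle, so that $\partial Z_0=Q$. Using the topological trivialization of $Q$, form
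\[
Z=Z_0\cup_Q(D^4\times\widehat W)\longrightarrow B=B_0\cup_{S^3}D^4 .
\]
This is an oriented topological fibre bundle, and $B$ is stably parallelizable.

The vertical tangent microbundle of $Z$ is stably trivialized on each of the two pieces, and on $Q$ the trivializations differ by \eqref{eq:diff}. Therefore $\tau_Z$ is stably the pull--back of $\xi$ by a map $Z\to S^n$ of degree $\pm1$. The signature theorem gives $\sigma(Z)=\pm\lambda(\xi)$, and Lemma~\ref{le:bundle} finishes the proof.
\end{proof}

\section{The invariant $\omega$ and the product formula}\label{s:omega}

\subsection{}
Throughout this section $n=4k\geq16$ and $V=\R^{n-4}$. For each $j$ let
\[
\partial_j:\pi_n(B\Top)\to\pi_{n-1}(E(\R^j))
\]
be the boundary map of the fibration $E(\R^j)\to B\Top(j)\to B\Top$. A class $\xi$ reduces to rank $j$ if and only if $\partial_j\xi=0$.

For any inner product space $U$, the spectrum $\Psi(U)$ is $(\dim U+2)$--connected by (F2). Moreover, the projection $S^U\wedge\Wh\to\Psi(U)$ is an isomorphism on $\pi_{\dim U+3}=\Z/2$, because $O(1)$ can only act trivially on $\Z/2$.

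\begin{defn}
For $\xi\in\pi_n(B\Top)$ set
\[
\omega(\xi)=t_*(\partial_{n-4}\xi)\in\pi_{n-1}(\Psi(V))=\Z/2 .
\]
\end{defn}

\begin{lemma}\label{le:relative}
The map $t_*:\pi_{n-1}(E(V),E_O(V))\to\pi_{n-1}(\Psi(V))$ is bijective.
\end{lemma}

\begin{proof}
Put $j=n-4\geq12$, so that $n-1=j+3$. Consider
\[
\pi_{j+3}(A_j,S^j)\longrightarrow\pi_{j+3}(E(\R^j),E_O(\R^j))\stackrel{t_*}{\longrightarrow}\pi_{j+3}(\Psi(\R^j)).
\]
The first map is onto, since $(E(\R^{j+1}),E_O(\R^{j+1}))$ is $(j+3)$--connected. The composite is bijective by (F2) and (F3). So both maps are bijective.
\end{proof}

\begin{prop}\label{pr:omega}
Every $\xi\in\Lambda_n$ reduces to rank $n-3$, and the following are equivalent:
\begin{enumerate}
\item $\xi$ reduces to rank $n-4$,
\item $16$ divides $\lambda(\xi)$,
\item $\omega(\xi)=0$.
\end{enumerate}
In particular $\omega(\xi)\equiv\lambda(\xi)/8\pmod 2$.
\end{prop}

\begin{proof}
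Let $j$ be $n-4$ or $n-3$. We claim that if $\partial_j\xi$ has zero image in $\pi_{n-1}(E(\R^j),E_O(\R^j))$, then $\partial_j\xi=0$. Indeed, in that case $\partial_j\xi$ comes from an element $x\in\pi_{n-1}(O/O(j))$. The image of $x$ in $\pi_{n-1}(G/G(j))$ is the boundary of $J\xi=0$. Since $n\leq 2j-3$, (F4) gives $x=0$.

For $j=n-3$ the relative group vanishes, which proves the first statement. For $j=n-4$ the claim and Lemma~\ref{le:relative} give (3) $\Rightarrow$ (1). The implication (1) $\Rightarrow$ (2) is Proposition~\ref{pr:sixteen}. If (2) holds, then $\xi$ is divisible by two by \eqref{eq:lambda}. This gives (3), as $\omega$ is a homomorphism.
\end{proof}

\subsection{}
Adding a trivial line bundle to $\xi$ removes the obstruction, by the first statement of Proposition~\ref{pr:omega}. A sufficiently twisted vector bundle does not remove it.

\begin{theorem}\label{th:product}
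Let $\xi\in\pi_n(B\Top)$ and let $M$ be a closed connected topological $n$--manifold. Let $\eta$ be a vector bundle of rank $r\geq 0$ over a closed connected smooth $r$--manifold $Y$. If
\[
\omega(\xi)\cdot\langle w_r(\eta),[Y]\rangle\neq0\quad\text{in }\Z/2,
\]
then the stable bundle $c^*\xi\times\eta$ over $M\times Y$ does not reduce to rank $n+r-4$.
\end{theorem}

\begin{proof}
Choose a metric on $\eta$. For a continuous functor $D$ from inner product spaces to pointed spaces, let $\Gamma(D)$ be the space of sections of the bundle over $Y$ with fibres $D(V\oplus\eta_y)$. The inclusions $V\to V\oplus\eta_y$ define a map
\[
e:D(V)\to\Gamma(D),
\]
which is natural in $D$.

\smallskip
{\it Step 1. The map $e$ for $D=\Omega^\infty\Psi$.} Let $H$ be the mod two Eilenberg--Mac\,Lane spectrum, and let $\Wh\to\Sigma^3H$ be the first Postnikov section. We have natural maps of functors of $U$,
\begin{equation}\label{eq:three}
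\Omega^\infty\Psi(U)\longleftarrow\Omega^\infty(S^U\wedge\Wh)\longrightarrow\Omega^\infty(S^U\wedge\Sigma^3H).
\end{equation}
All three spaces are $(\dim U+2)$--connected, and both maps are isomorphisms on $\pi_{\dim U+3}=\Z/2$. For $U=V\oplus\eta_y$ this degree is $n-1+r$, and $\dim Y=r$. By obstruction theory the three section spaces are $(n-2)$--connected, with
\[
\pi_{n-1}=H^r(Y;\Z/2)=\Z/2 ,
\]
and the maps \eqref{eq:three} induce isomorphisms on this group.

For the third functor, $e$ is the smash product with the inclusions $S^0\to S^{\eta_y}$ given by the zero section of $\eta$. So on $\pi_{n-1}$ it is multiplication by the mod two Euler class $w_r(\eta)$. By naturality the same holds for the first functor. Consequently the element
\begin{equation}\label{eq:nonzero}
t_*e_*(\partial_{n-4}\xi)=e_*(\omega(\xi))=\omega(\xi)\,w_r(\eta)\in\pi_{n-1}(\Gamma(\Omega^\infty\Psi))
\end{equation}
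is nonzero. Let $\iota\in H^{n-1}(\Gamma(E);\Z/2)$ be the pull--back under $t$ of the fundamental class of the $(n-2)$--connected space $\Gamma(\Omega^\infty\Psi)$. By \eqref{eq:nonzero}, $\iota$ is nonzero on $e_*(\partial_{n-4}\xi)$.

\smallskip
{\it Step 2. The obstruction.} Write $M=M_0\cup D^n$, where $D^n$ is a coordinate ball and $\partial M_0=S^{n-1}$. Let $\gamma:S^{n-1}\to\Top(V\oplus\R^\infty)$ be a clutching function of $\xi$. Its projection $\bar\gamma:S^{n-1}\to E(V)$ represents $\pm\partial_{n-4}\xi$. The bundle $c^*\xi\times\eta$ is obtained from two copies of $V\oplus\eta\oplus\R^\infty$, over $M_0\times Y$ and over $D^n\times Y$. They are glued by $\gamma$ on $V\oplus\R^\infty$ and by the identity on $\eta$.

Suppose that it reduces to rank $n+r-4$. A reduction is a section of the associated bundle with fibres $E(V\oplus\eta_y)$. It therefore gives two maps
\[
s:M_0\to\Gamma(E),\qquad s':D^n\to\Gamma(E),
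\]
with $s(z)=\gamma(z)\cdot s'(z)$ for $z\in S^{n-1}$. The fibres $E(V\oplus\eta_y)$ are $(n+r-5)$--connected, so $\Gamma(E)$ is connected. Thus $s'$ is homotopic to the constant map at the base section. It follows that $s|_{S^{n-1}}$ is homotopic to $e\circ\bar\gamma$. By Step 1,
\[
\langle s^*\iota,[S^{n-1}]\rangle\neq0 .
\]
This is impossible, because $S^{n-1}=\partial M_0$ is zero in $H_{n-1}(M_0;\Z/2)$.
\end{proof}

\section{The proof of Theorems~\ref{th:main} and \ref{th:eucl}}\label{s:proof}

\subsection{Proof of Theorem~\ref{th:main}}
Let $k\geq4$ and $P=P^{4k}$. By \eqref{eq:xiM} and Proposition~\ref{pr:omega} we have $\nu_P=c^*\xi_P$ with $\omega(\xi_P)\neq0$.

Assume first that $q\geq12$, and write $q+4=4k+r$ with $k\geq4$ and $0\leq r\leq3$. Consider the pair \eqref{eq:example}. The submanifold is locally flat by \ref{ss:P}, and it has dimension $q+4$ and codimension $q$. Its stable normal class is $c^*\xi_P\times\eta$, where $\eta$ is the product of $r$ M\"obius line bundles over $Y=(\RP^1)^r$. The class $w_r(\eta)$ is the product of the $r$ standard generators of $H^1(Y;\Z/2)$, so it is nonzero. By Theorem~\ref{th:product} the stable normal class does not reduce to rank $q$.

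If $3\leq q<12$, take $P^{16}\subset S^{16+q}$. Its stable normal class does not reduce to rank $12$, by Theorem~\ref{th:product} with $r=0$. So it does not reduce to rank $q$.

In both cases we have a pair $M'\subset N'$ of codimension $q$, with $\dim M'=\max\{q+4,16\}\leq n$. If $j=n-\dim M'$ is positive, replace the pair by $M'\times S^j\subset N'\times S^j$. The new stable normal class restricts to the old one, so it does not reduce to rank $q$ either. Lemma~\ref{le:normal}(a) now proves part (a).

Part (b) follows from (a) and the existence theorems of \cite{Brown,KS2,Stern}. Stern's condition $q\geq7$ holds because $n-3\geq13$. \qed

\subsection{Proof of Theorem~\ref{th:eucl}}
By Lemma~\ref{le:normal}(b) we have to study the reductions of $\nu_M$.

(a) By \eqref{eq:xiM} and Proposition~\ref{pr:omega}, the bundle $\xi_M$ reduces to rank $n-3$, and to rank $n-4$ if $16$ divides $\sigma(M)$. The same then holds for $\nu_M=c^*\xi_M$. If $16$ does not divide $\sigma(M)$, then $\omega(\xi_M)\neq0$. In that case $\nu_M$ does not reduce to rank $n-4$, by Theorem~\ref{th:product} with $r=0$.

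(b) Write $n=4k+i$ with $0\leq i\leq3$. Take $M=P^{4k}\times Y_i$, where
\[
Y_0=\text{point},\qquad Y_1=S^1,\qquad Y_2=\RP^2,\qquad Y_3=\RP^2\times S^1 .
\]
Each $Y_i$ embeds smoothly in $\R^{i+2}$. So $M$ has a locally flat embedding in $\R^{4k+3}\times\R^{i+2}=\R^{n+5}$.

For $i\leq1$ restrict $\nu_M$ to $P^{4k}$. This shows that it does not reduce to rank $4k-4$. For $i\geq2$ restrict it to $P^{4k}\times\RP^1$. The stable normal bundle of $\RP^2$ restricts to the M\"obius bundle on $\RP^1$, so by Theorem~\ref{th:product} $\nu_M$ does not reduce to rank $4k-3$. For $i=0,1,2,3$ the excluded ranks are $n-4$, $n-5$, $n-5$ and $n-6$ respectively. In all cases rank $n-6$ is excluded. \qed

\section{Examples}\label{s:ex}

\subsection{}
We list three special cases.

\begin{example}[Milnor's manifold]
Let $k\geq3$ and $q\geq3$. A locally flat embedding $P^{4k}\subset\R^{4k+q}$ has a normal microbundle if and only if $q\geq4k-3$. Existence is Stern's theorem, and for $k\geq4$ non--existence follows from Theorem~\ref{th:eucl}(a).

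For $k=3$ the Milnor fibre $F$ is homotopy equivalent to a wedge of $6$--spheres, while $E(\R^8)$ is $7$--connected. So a reduction of $\nu_P$ to rank $8$ could be made trivial over $F$, and would descend to a reduction of $\xi_P$ over $P/F=S^{12}$. Proposition~\ref{pr:sixteen} excludes this.
\end{example}

\begin{example}[Spheres and other prescribed submanifolds]
Let $M$ be any closed connected PL manifold of dimension $n=4k\geq16$, and let $3\leq q\leq n-4$. We have $G(q)/\widetilde{PL}(q)\simeq G/PL$ \cite{RSblock} and $\pi_n(G/PL)=\pi_n(G/\Top)$. So a generator $\xi$ of $\Lambda_n$ is the stable class of a PL block bundle of rank $q$. Pull this block bundle back to $M$, and let $N$ be the double of its total space. Then $M\subset N$ has stable normal class $c^*\xi$, and by Theorem~\ref{th:product} it has no normal microbundle. For instance, there is a $16$--sphere in a $28$--manifold with no normal microbundle.
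\end{example}

\begin{example}[Cohen's bound]\label{ex:cohen}
Since $\alpha(60)=4$, every closed smooth $60$--manifold immerses in $\R^{116}$. The PL manifold $P^{60}$ has a locally flat embedding in $\R^{63}$, but it does not immerse in $\R^{116}$ with a normal microbundle. By Theorem~\ref{th:eucl}(b), Cohen's bound also fails in this sense in every dimension $n$ with $\alpha(n)\geq6$. This says nothing about locally flat immersions without normal microbundles.
\end{example}

\section{Final remark. The obstruction in codimension $n-4$}

\subsection{}
Let $n=4k\geq16$ and $q=n-4$. In this codimension there is only one obstruction, and Milnor's manifold changes it.

Rourke and Sanderson \cite{RStop} classify the germs of codimension $q$ neighbourhoods of a topological manifold by homotopy classes of maps to a space $B\widetilde{\Top}(q)$. This space is the homotopy pull--back of $B\Top\to BG\leftarrow BG(q)$. A normal microbundle exists if and only if the classifying map lifts to $B\Top(q)$.

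The fibre of $B\Top(q)\to B\widetilde{\Top}(q)$ is the fibre of $E(\R^q)\to G/G(q)$. By (F4), its homotopy groups in degrees at most $n-1$ are those of the pair $(E(\R^q),E_O(\R^q))$. So it is $(n-2)$--connected, and its $(n-1)$-st homotopy group is $\Z/2$ by Lemma~\ref{le:relative}. For connected $M^n\subset N^{2n-4}$ the only obstruction to a lift therefore lies in $H^n(M;\Z/2)=\Z/2$.

For a connected sum of pairs, the classifying map factors through the wedge of the two submanifolds, so the obstructions add. The obstruction of $P^n\subset S^{2n-4}$ is nonzero by Theorem~\ref{th:eucl}(a). This gives the following statement.

\begin{prop}
Let $n=4k\geq16$, and let $M^n\subset N^{2n-4}$ be a closed connected locally flat submanifold. Then exactly one of the submanifolds
\[
M\subset N\qquad\text{and}\qquad M\,\#\,P^n\subset N\,\#\,S^{2n-4}\cong N
\]
has a normal microbundle.
\end{prop}

\begin{thebibliography}{99}

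\bibitem{Atiyah} M.~F. Atiyah. The signature of fibre-bundles. In {\em Global Analysis (Papers in Honor of K.~Kodaira)}, 73--84. Univ. Tokyo Press, 1969.

\bibitem{BW} M.~B\"okstedt and F.~Waldhausen. The map $BSG\to A(*)\to QS^0$. In {\em Algebraic topology and algebraic K-theory}, Ann. of Math. Stud. 113, 418--431, 1987.

\bibitem{Brieskorn} E.~Brieskorn. Beispiele zur Differentialtopologie von Singularit\"aten. {\em Invent. Math.}, 2:1--14, 1966.

\bibitem{Brown} M.~Brown. Locally flat imbeddings of topological manifolds. {\em Ann. of Math.}, 75:331--341, 1962.

\bibitem{BL} D.~Burghelea and R.~Lashof. The homotopy type of the space of diffeomorphisms, I. {\em Trans. AMS}, 196:1--36, 1974.

\bibitem{Cerf} J.~Cerf. La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie. {\em Publ. Math. IHES}, 39:5--173, 1970.

\bibitem{Cohen} R.~L. Cohen. The immersion conjecture for differentiable manifolds. {\em Ann. of Math.}, 122:237--328, 1985.

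\bibitem{CS} D.~Crowley and T.~Schick. The Gromoll filtration, $KO$-characteristic classes and metrics of positive scalar curvature. {\em Geom. Topol.}, 17:1773--1789, 2013.

\bibitem{GRW} S.~Galatius and O.~Randal-Williams. Homological stability for moduli spaces of high dimensional manifolds. I, {\em J. Amer. Math. Soc.}, 31:215--264, 2018. II, {\em Ann. of Math.}, 186:127--204, 2017.

\bibitem{GRWPont} S.~Galatius and O.~Randal-Williams. Algebraic independence of topological Pontryagin classes. {\em J. Reine Angew. Math.}, 802:287--305, 2023.

\bibitem{Haefliger} A.~Haefliger. Differentiable embeddings of $S^n$ in $S^{n+q}$ for $q>2$. {\em Ann. of Math.}, 83:402--436, 1966.

\bibitem{HW} A.~Haefliger and C.~T.~C. Wall. Piecewise linear bundles in the stable range. {\em Topology}, 4:209--214, 1965.

\bibitem{HirschOpen} M.~W. Hirsch. On imbedding differentiable manifolds in Euclidean space. {\em Ann. of Math.}, 73:566--571, 1961.

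\bibitem{HirschNormal} M.~W. Hirsch. On normal microbundles. {\em Topology}, 5:229--240, 1966.

\bibitem{Igusa} K.~Igusa. The stability theorem for smooth pseudoisotopies. {\em K-Theory}, 2:1--355, 1988.

\bibitem{KM} M.~Kervaire and J.~Milnor. Groups of homotopy spheres, I. {\em Ann. of Math.}, 77:504--537, 1963.

\bibitem{KS2} R.~Kirby and L.~Siebenmann. Normal bundles for codimension 2 locally flat imbeddings. In {\em Geometric Topology}, Lecture Notes in Math. 438, 310--324. Springer, 1975.

\bibitem{KS} R.~Kirby and L.~Siebenmann. {\em Foundational essays on topological manifolds, smoothings, and triangulations}. Ann. of Math. Stud. 88, 1977.

\bibitem{Kister} J.~M. Kister. Microbundles are fibre bundles. {\em Ann. of Math.}, 80:190--199, 1964.

\bibitem{KK} M.~Krannich and A.~Kupers. Some Hermitian K-groups via geometric topology. {\em Proc. AMS}, 149:2745--2752, 2021.

\bibitem{Meyer} W.~Meyer. {\em Die Signatur von lokalen Koeffizientensystemen und Faserb\"undeln}. Bonner Math. Schriften 53, 1972.

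\bibitem{MilnorMicro} J.~Milnor. Microbundles, I. {\em Topology}, 3, suppl.~1:53--80, 1964.

\bibitem{MilnorSing} J.~Milnor. {\em Singular points of complex hypersurfaces}. Ann. of Math. Stud. 61, 1968.

\bibitem{Rognes} J.~Rognes. Two-primary algebraic K-theory of pointed spaces. {\em Topology}, 41:873--926, 2002.

\bibitem{RSexample} C.~P. Rourke and B.~J. Sanderson. An embedding without a normal microbundle. {\em Invent. Math.}, 3:293--299, 1967.

\bibitem{RSblock} C.~P. Rourke and B.~J. Sanderson. Block bundles, I, II, III. {\em Ann. of Math.}, 87, 1968.

\bibitem{RStop} C.~P. Rourke and B.~J. Sanderson. On topological neighbourhoods. {\em Compositio Math.}, 22:387--424, 1970.

\bibitem{Stern} R.~J. Stern. On topological and piecewise linear vector fields. {\em Topology}, 14:257--269, 1975.

\bibitem{Wald} F.~Waldhausen. Algebraic K-theory of spaces, a manifold approach. In {\em Current trends in algebraic topology, Part 1}, CMS Conf. Proc. 2, 141--184, 1982.

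\bibitem{WeissGromoll} M.~Weiss. Sph\`eres exotiques et l'espace de Whitehead. {\em C. R. Acad. Sci. Paris}, 317:885--888, 1993.

\bibitem{WeissOC} M.~Weiss. Orthogonal calculus. {\em Trans. AMS}, 347:3743--3796, 1995.

\bibitem{WW1} M.~Weiss and B.~Williams. Automorphisms of manifolds and algebraic K-theory, I. {\em K-Theory}, 1:575--626, 1988.

\bibitem{WWsurvey} M.~Weiss and B.~Williams. Automorphisms of manifolds. In {\em Surveys on surgery theory, Vol.~2}, Ann. of Math. Stud. 149, 165--220, 2001.

\bibitem{Zeeman} E.~C. Zeeman. Unknotting combinatorial balls. {\em Ann. of Math.}, 78:501--526, 1963.

\end{thebibliography}
\end{document}
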